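# The structure and recognition of parafree groups

Claude

*Autonomous unpublished manuscript*

## Abstract

A finitely generated group is **parafree** when

1. its nilpotent quotients are those of a free group, and
2. it is residually nilpotent.

Morales described the parafree amalgams and HNN extensions over cyclic subgroups. In the HNN case his description involves a residual condition for which no general test was known. We characterise the parafree graphs of groups with arbitrary edge groups, and we give an algorithm that recognises parafree groups among the finitely presented groups with solvable word problem.

Both results rest on a structure theorem: every parafree group is virtually free-by-cyclic. This proves Baumslag's Parafree conjecture in its strong form and shows that parafree groups are finitely presented. We also deduce that finitely generated free groups are determined by their finite quotients, which answers a question of Remeslennikov.

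## 1. Introduction

This paper concerns groups that cannot be told apart from free groups by their finite or nilpotent quotients. The finite case is the subject of an old problem.

**Remeslennikov's Question.** Must a finitely generated residually finite group be free if it has the profinite completion of a free group?

The nilpotent analogue fails: Baumslag [Bau67, Bau69] found many parafree groups that are not free. His **Parafree conjecture** predicts that a parafree group $G$ satisfies $H_2(G;\mathbb Z)=0$, and its strong form adds that $\operatorname{cd}G\le 2$. It has also been open whether $G$ must be finitely presented.

The main theorems of Morales [Mor, §§9.1–9.2] treat splittings over $\mathbb Z$. An amalgam $U*_{u=v}V$ is parafree exactly when $U$ and $V$ are parafree, $uv^{-1}$ is not a proper power in $(U*V)_{\rm ab}$, and one of $u,v$ is not a proper power in its factor. For an HNN extension $W=\langle U,t\mid tut^{-1}=v\rangle$, the three analogous conditions must be supplemented by

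$$(*)\qquad u\text{ survives in some finite nilpotent quotient of }W.$$

Jaikin-Zapirain and Morales [JM] extended this to finite graphs of groups. In these results the edge groups are cyclic, and $(*)$ is made checkable only when $U_{\rm ab}$ has rank two. We remove both limitations.

Fix a prime $p$ and put $k=\mathbb F_p$. We need three definitions.

- Following Levine [Lev], a finite set $S\subseteq W$ is **invisible** if $S\subseteq[\langle\langle S\rangle\rangle,W]$.
- A **factor splitting** of a group $H$ is a decomposition
 $$H=\langle F,t\mid tat^{-1}=\theta(a),\ a\in A\rangle,$$
 where $F$ is free of finite rank $f$ and $\theta\colon A\to B$ is an isomorphism between free factors of $F$ of rank $m$. For a basis $x_1,\dots,x_m$ of $A$, let $\alpha$ and $\beta$ be the $m\times f$ matrices over $kF$ of Fox derivatives of the $x_i$ and of the $\theta(x_i)$. Put $\Lambda=\binom{\alpha}{\beta}$.
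- The splitting is **$p$-independent** if, for some finite $p$-quotient $P$ of $H$, the kernel of $\Lambda\colon (kP)^{2m}\to(kP)^f$ has dimension less than $|P|$.

**Theorem A (Parafree graphs of groups).** *Let $W\ne1$ be the fundamental group of a finite graph of groups $(\mathcal G,\Gamma)$ with finitely generated vertex groups and arbitrary edge groups. Let*
$$\partial_i\colon\bigoplus_e H_i(\mathcal G(e);\mathbb Z)\longrightarrow\bigoplus_v H_i(\mathcal G(v);\mathbb Z)$$
*be the Mayer–Vietoris maps. Then $W$ is parafree if and only if the following hold.*

1. *The map $\partial_2$ is surjective.*
2. *The map $\partial_1$ is injective and has torsion-free cokernel.*
3. *No invisible finite subset of $W$ contains a non-trivial element.*

*Given (1) and (2), condition (3) is equivalent to:*

*(3′) Some subgroup of $W$ that is open in the pro-$p$ topology has a $p$-independent factor splitting.*

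The failure of (3) and the validity of (3′) both have finite witnesses. This leads to a decision procedure.

**Theorem B (Recognition of parafree groups).**

1. *There is an algorithm which, given a finite presentation of $W$ and a solution to its word problem, decides whether $W$ is parafree.*
2. *There is an algorithm which decides whether the fundamental group of a finite graph of parafree groups with finitely generated edge groups is parafree.*
3. *Given a finite presentation of a group $W$ with the nilpotent quotients of a free group, one can compute a finite presentation of $W/\bigcap_i\gamma_iW$ and solve its word problem. In particular, $(*)$ is decidable whenever Morales's other conditions hold.*

By the Adian–Rabin theorem, the solution to the word problem cannot be dropped from (1). The main input for Theorems A and B is the following.

**Theorem C (The strong Parafree conjecture).** *Every non-trivial parafree group $G$ is virtually free-by-cyclic. Moreover, $G$ is finitely presented and coherent, $\operatorname{cd}G\le2$, and $H_2(G;\mathbb Z)=0$.*

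We then show that finitely presented $kG$-modules are residually finite, and deduce the last result.

**Theorem D (Profinite rigidity of free groups).** *A finitely generated residually finite group with the profinite completion of the free group $F_n$ is isomorphic to $F_n$.*

The closest earlier results on Theorem C assume that $\operatorname{cd}G\le2$. Under that assumption, Fisher and Klinge [FK] showed that the Parafree conjecture holds for $G$ exactly when its lower central series is eventually free. Fisher, Linton and Sánchez-Peralta [FLS] showed that it holds exactly when $G$ is coherent. For the one-relator case see Kochloukova [Koc]. The conjecture fails without finite generation [Bou], and Ionin and Mikhailov [IM] disproved its analogues for Lie rings and associative algebras.

Theorem D was known for several classes, among them limit groups [Wil]. Its reduction to parafree groups is due to Jaikin-Zapirain [Jai1].

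Our starting point is Kielak's theorem [Kie] on Novikov rings of RFRS groups. Kielak–Linton [KL] and Fisher [Fis] used it to find kernels of smaller cohomological dimension. In the appendix to [FLS], Linton showed that cubulated locally hyperbolic groups virtually map onto $\mathbb Z$ with kernel a free product of free and surface groups. We apply Kielak's theorem to a maximal independent family of relations, which need not define the group, and combine it with the Almost Stability Theorem [DD]. No finiteness hypothesis beyond finite generation is then needed. The sufficiency of (3′) uses the method of torsion-free modules from [Jai2, Mor, JM].

### 1.1 Structure of the exposition

- **Section 2** collects the results that we quote on parafree groups and division rings.
- **Section 3** proves a structure theorem for all finitely generated RFRS groups.
- **Section 4** deduces Theorem C.
- **Section 5** finds a well-behaved factor splitting of a finite-index subgroup.
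- **Section 6** constructs finite quotients of modules and proves Theorem D.
- **Section 7** proves Theorems A and B.

### 1.2 Notation and conventions

1. Parafree groups are finitely generated. A finitely generated group has **free nilpotent genus** if its nilpotent quotients are those of a free group. We put $\gamma_\omega W=\bigcap_i\gamma_iW$.
2. A subgroup is **$p$-open** if it contains a normal subgroup of finite $p$-power index. A $p$-open subgroup of a $p$-open subgroup is $p$-open.
3. **Free-by-cyclic** means $N\rtimes\mathbb Z$ with $N$ free, possibly of infinite rank.
4. Modules are left modules unless stated otherwise, and matrices act on row vectors from the right.
5. We write $I_G$ for the augmentation ideal of $kG$. For $S\le G$, we write $I_S^G$ for the left ideal generated by $I_S$. If $S$ is a free factor of a free group $F$, then $I_S^F$ is a direct summand of $I_F$ with a free complement. In particular, $\alpha$ and $\beta$ have right inverses over $kF$.

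## 2. Parafree groups and division rings

### 2.1 Parafree groups

Let $G\neq1$ be parafree, with $G_{\rm ab}\cong\mathbb Z^n$. We use the following facts.

- **(P1)** The group $G$ is bi-orderable and embeds in its pro-$p$ completion $G_{\hat p}$, which is free pro-$p$ of rank $n$. The pro-$p$ completion of a $p$-open subgroup is open in $G_{\hat p}$, and so is also free [Mor, Chapters 2, 5, 8].
- **(P2)** Two-generator subgroups of $G$ are free [Bau69, Theorem 4.2].
- **(P3)** A finitely generated dense subgroup of a free pro-$p$ group of rank $r$ has $b_1^{(2)}\ge r-1$ [BR, Proposition 7.5]. Moreover, $b_1^{(2)}(G)=n-1$ [Mor, §8.2].

By Stallings [Sta], a finitely generated group $W$ with $H_1(W;\mathbb Z)$ torsion-free and $H_2(W;\mathbb Z)=0$ has free nilpotent genus. If $W$ has free nilpotent genus, then $W/\gamma_\omega W$ is parafree.

**Lemma 2.1.** *Let $G$ be parafree and let $1\ne Q\le G$ be finitely generated. If $h\in G$ normalises $Q$, then a positive power of $h$ lies in $Q$.*

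*Proof.* Otherwise $S=\langle Q,h\rangle\cong Q\rtimes\mathbb Z$. This group has a finitely generated infinite normal subgroup of infinite index, so $b_1^{(2)}(S)=0$ [Gab, Theorem 6.8]. The closure of $S$ in $G_{\hat p}$ is free pro-$p$, and by (P3) it is procyclic. Thus $S$ is abelian and contains $\mathbb Z^2$, contrary to (P2). ∎

### 2.2 Malcev–Neumann series

For a bi-ordered group $G$, let $k((G))$ be the division ring of series with well-ordered support. If $S\le G$, then $k((S))\subseteq k((G))$, and the multiplication map

$$k((S))\otimes_{kS}kG\longrightarrow k((G))\tag{2.1}$$

is injective, because distinct cosets of $S$ are disjoint.

**Proposition 2.2** ([Jai2, §3], [Mor, §7.5]). *Let $G$ be a finitely generated residually-$p$ group with $G_{\hat p}$ free, and give it any bi-order. For every finitely generated $kG$-module $M$,*
$$\dim_{k((G))}k((G))\otimes_{kG}M=\inf_P\frac{\dim_k kP\otimes_{kG}M}{|P|},$$
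*where $P$ runs over the finite $p$-quotients of $G$.*

The references state this with a limit along a cofinal chain. The limit is an infimum because, for a surjection $P'\to P$ of $p$-groups, $kP'$ is filtered by $|P'|/|P|$ copies of $kP$.

### 2.3 RFRS groups and Novikov rings

An **RFRS chain** in $G$ is a chain $G=G_0\ge G_1\ge\cdots$ of finite-index normal subgroups with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbb Q)$. A group with such a chain is called RFRS. It is torsion-free.

If $G$ is parafree, then $G_{i+1}=G_i^p[G_i,G_i]$ defines an RFRS chain of $p$-open subgroups. Indeed, by (P1) the group $(G_i)_{\rm ab}$ has no $p$-torsion.

Let $G$ be RFRS and let $\mathcal D(G)\supseteq\mathbb QG$ be its Linnell division ring, so that $b_i^{(2)}(G)=\dim_{\mathcal D(G)}H_i(G;\mathcal D(G))$. We use two standard properties; see [OS, §3].

- **(D1)** If $H\trianglelefteq G$ has finite index, then $\mathcal D(G)=\mathcal D(H)\otimes_{\mathbb QH}\mathbb QG$.
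- **(D2)** Let $\phi\colon H\to\mathbb Z$ be onto, with kernel $N$, and let $\phi(t)=1$. Then $\mathcal D(H)$ is the Ore ring of fractions of the skew Laurent polynomial ring $\mathcal D(N)[t,t^{-1}]$.

The **Novikov rings** of $\phi$ are the skew Laurent series rings $R^+=\mathbb QN((t))$ and $R^-=\mathbb QN((t^{-1}))$. By (D2), for each choice of sign, $R^\pm$ and $\mathcal D(H)$ lie in the common ring $\mathcal D(N)((t^{\pm1}))$.

**Theorem 2.3 (Kielak).** *Let $G\ne1$ be finitely generated, with an RFRS chain $(G_i)$. Let $J_0$ be a square matrix over $\mathbb QG$ that is invertible over $\mathcal D(G)$. Then there are $H=G_i$ and an epimorphism $\phi\colon H\to\mathbb Z$ such that $J_0$, regarded as a larger matrix over $\mathbb QH$, is invertible over both $R^+$ and $R^-$.*

This is [Kie, Theorem 5.2], applied to the two-term complex defined by $J_0$. The subgroup constructed in that proof is a term of the given chain; see [Kie, §4]. This last point is not needed for Theorems C and D.

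## 3. Kernels of characters of RFRS groups

We use the **Almost Stability Theorem** [DD, Theorem III.8.5] in the following form. Let a group $N$ act freely on a set $\mathcal E$. Let $\mathcal V$ be an $N$-invariant class of functions $\mathcal E\to\mathbb Q$ under the relation of agreeing outside a finite set. Then $\mathcal V$ is the vertex set of an $N$-tree with finite edge stabilisers.

**Theorem 3.1 (Virtual structure of RFRS groups).** *Let $G\ne1$ be finitely generated, with an RFRS chain $(G_i)$. Then some $H=G_i$ has an epimorphism $\phi\colon H\to\mathbb Z$ whose kernel is the free product of a finitely generated group and a free group.*

*Proof.* Let $\mathcal X$ be the Cayley graph of $G$ for a finite generating set. Let $C=C_1(\mathcal X;\mathbb Q)\cong(\mathbb QG)^d$, and let $L\le C$ be the module of cycles. If $L=0$, then $G$ is free and there is nothing to prove.

Otherwise, choose finitely many elements of $L$ that form a basis of the left $\mathcal D(G)$-span of $L$ in $\mathcal D(G)^d$. They need not generate $L$. Let $J$ be the matrix with these rows. For a suitable coordinate projection $\Pi$, the square matrix $J\Pi$ is invertible over $\mathcal D(G)$.

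Apply Theorem 2.3 to $J\Pi$, and put $N=\ker\phi$ and $R=\mathbb QH$. From now on we regard $C$ as a free $R$-module on finitely many edges $e_i$, and $J$ and $\Pi$ as matrices over $R$. The **height** of $h\in H$, and of the edge $he_i$, is $\phi(h)$. We divide the rest of the proof into two lemmas.

**Lemma 3.2.** *There are $w\ge0$ and a $\mathbb QN$-linear map $\pi\colon C\to L$ such that, for every $c\in L$, the cycle $c-\pi(c)$ is supported on edges of height in $[-w,w]$.*

The matrices $S^\pm=\Pi(J\Pi)^{-1}$ over $R^\pm$ satisfy $JS^\pm=1$. By (D1), each $c\in L$ equals $\lambda J$ for a vector $\lambda$ over $\mathcal D(H)$. Computing in $\mathcal D(N)((t^{\pm1}))$ gives $cS^\pm=\lambda$. Hence

$$c=cS^+J\ \text{ over }R^+,\qquad c=cS^-J\ \text{ over }R^-.\tag{3.1}$$

Write $y_{<0}$ and $y_{\ge0}$ for the parts of a series $y$ of negative and of non-negative height. For $x\in C$, define
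$$\pi(x)=(xS^+)_{<0}\,J+(xS^-)_{\ge0}\,J.$$
Both truncations are finite sums, so $\pi(x)\in L$. The map $\pi$ is $\mathbb QN$-linear because $N$ preserves heights.

Choose $w$ so that the entries of $J$ are supported in heights $[-w,w]$. For $c\in L$, the two identities (3.1) give
$$c-\pi(c)=(cS^+)_{\ge0}J-(cS^-)_{\ge0}J,\qquad c-\pi(c)=(cS^-)_{<0}J-(cS^+)_{<0}J.$$
The first expression involves only heights $\ge-w$, and the second only heights $\le w$. This proves Lemma 3.2.

**Lemma 3.3.** *There are a finitely generated subgroup $N_1\le N$ and an action of $N$ on a tree with trivial edge stabilisers, such that each vertex stabiliser has a finite-index subgroup conjugate into $N_1$.*

The edges of height in $[-w,w]$ form a finite set in the connected graph $N\backslash\mathcal X$. Choose a finite connected subgraph containing them, and let $\mathcal Y\subseteq\mathcal X$ be its preimage. The group $N$ permutes the components of $\mathcal Y$ transitively. The stabiliser $N_1$ of a component $\mathcal Y_0$ acts freely and cocompactly on it, and so is finitely generated.

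Collapse each component of $\mathcal Y$ to a vertex, obtaining $q\colon\mathcal X\to\mathcal Z$. The group $N$ acts freely on the edge set $\mathcal E$ of $\mathcal Z$. Each vertex stabiliser in $\mathcal Z$ is trivial or conjugate to $N_1$.

Fix a vertex $x_0\in\mathcal Y_0$ and put $z_0=q(x_0)$. For $g\in N$, choose a path $c_g$ from $x_0$ to $gx_0$, and set
$$\delta(g)=q\bigl(c_g-\pi(c_g)\bigr)\in C_1(\mathcal Z;\mathbb Q).$$
By Lemma 3.2, the map $q(1-\pi)$ vanishes on $L$. Thus $\delta(g)$ does not depend on the path, and $\delta(gh)=\delta(g)+g\delta(h)$. Since $\pi$ takes values in cycles, $\partial\delta(g)=gz_0-z_0$.

The module $\mathbb Q^{\mathcal E}$ of all functions on $\mathcal E$ is coinduced. Hence $\delta(g)=g\xi-\xi$ for some $\xi\in\mathbb Q^{\mathcal E}$, and the class $\xi+C_1(\mathcal Z;\mathbb Q)$ is $N$-invariant. By the Almost Stability Theorem it is the vertex set of an $N$-tree with finite edge stabilisers. These are trivial because $N$ is torsion-free.

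If $g$ fixes the vertex $\xi+x$, then $\delta(g)=x-gx$. Taking boundaries shows that $g$ fixes the $0$-chain $z_0+\partial x$. This chain has finite support, and its coefficients sum to $1$. So the stabiliser of $\xi+x$ has a finite orbit of vertices in $\mathcal Z$. This proves Lemma 3.3.

By Bass–Serre theory, $N$ is the free product of a free group and of the non-trivial vertex stabilisers $N_v$, one for each orbit. Choose the representatives $v$ so that $N_v\cap N_1$ has finite index in $N_v$. In particular $N_v\cap N_1\ne1$.

These vertices lie in distinct $N_1$-orbits, so the free product of the groups $N_v\cap N_1$ is a free factor of $N_1$. By Grushko's theorem there are finitely many of them, and each is finitely generated. The same is then true of the $N_v$. ∎

## 4. The Parafree conjecture

**Proposition 4.1.** *A non-trivial parafree group has a $p$-open free-by-cyclic subgroup.*

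*Proof.* Apply Theorem 3.1 to the chain of §2.3, and let $\phi(t)=1$. By Grushko's theorem,
$$N=\ker\phi=Q_1*\cdots*Q_s*\Phi,$$
where $\Phi$ is free and the $Q_i$ are finitely generated, non-cyclic and freely indecomposable. By Kurosh's theorem, conjugation by $t$ permutes the $N$-conjugacy classes of the $Q_i$. If $s\ge1$, some $h\in H$ with $\phi(h)\neq0$ therefore normalises $Q_1$. This contradicts Lemma 2.1, so $N$ is free. ∎

*Proof of Theorem C.* Let $H=N\rtimes\langle t\rangle$ be given by Proposition 4.1. By Feighn and Handel [FH, Theorem 1.2], $H$ is coherent and has a finite classifying space of dimension at most two. Hence $G$ is coherent and finitely presented. As $G$ is torsion-free, Serre's theorem gives $\operatorname{cd}G\le2$ [Bro, VIII.3.1]. In particular, $G$ is of type FP.

Since $N$ is free, Shapiro's lemma gives
$$H_2(H;\mathcal D(N)[t,t^{-1}])=H_2(N;\mathcal D(N))=0.$$
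Ore localisation is flat, so $b_2^{(2)}(H)=0$ by (D2). Let $n$ be the rank of $G_{\rm ab}$. By (P3),
$$\chi(H)=-b_1^{(2)}(H)=-[G:H](n-1).$$
The Euler characteristic is multiplicative [Bro, IX.6.3], so $1-n+b_2(G)=\chi(G)=1-n$. Thus $H_2(G;\mathbb Z)$ has rank zero. It is torsion-free because $\operatorname{cd}G\le2$, and so it vanishes. ∎

## 5. HNN extensions over free factors

Linton [Lin, Theorem 4.1], refining [FH], proved that every finitely generated free-by-cyclic group has a factor splitting.

Given a factor splitting of $H$, define $\phi\colon H\to\mathbb Z$ by $\phi(F)=0$ and $\phi(t)=1$. Put
$$N=\ker\phi,\qquad A_j=t^jAt^{-j},\qquad F_{i,j}=\langle t^lFt^{-l}: i\le l<j\rangle .$$
Then $N$ is the fundamental group of a line of groups with vertex groups $t^jFt^{-j}$ and edge groups $A_j$. Each edge group is a free factor of both adjacent vertex groups. Hence $N$ is free, and every $A_j$ and $F_{i,j}$ is a free factor of $N$.

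For $w\ge1$, the subgroup $H_w=\langle N,t^w\rangle$ has a factor splitting with base $F_{0,w}$ and associated subgroups $A_0$ and $A_w$.

**Proposition 5.1.** *A non-trivial parafree group has a $p$-open subgroup $H$ with a factor splitting such that:*

- *(a) $A\cap gBg^{-1}=1$ for all $g\in F$;*
- *(b) the rows of $\Lambda$ are left linearly independent over $k((H))$, for a bi-order on $H$.*

*Proof.* Start with a factor splitting of the subgroup $H$ from Proposition 4.1, and fix a bi-order. We show that $H_w$ satisfies (a) and (b) for all large $w$. It then suffices to take $w$ to be a large power of $p$.

**(a)** Let $\mathcal F_w$ be the set of $N$-conjugacy classes of the non-trivial groups $A_0\cap gA_wg^{-1}$, with $g\in N$. By Kurosh's theorem, $\mathcal F_w$ is a free factor system of $A_0$. That is, it is finite, and the free product of suitable representatives is a free factor of $A_0$.

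A group $A_0\cap gA_{w+1}g^{-1}$ fixes a path in the Bass–Serre tree of the line of groups. This path contains an edge lying over $A_j$ for each $0\le j\le w+1$. So every member of $\mathcal F_{w+1}$ is conjugate into a member of $\mathcal F_w$, and also into a member of $t\mathcal F_wt^{-1}$.

The quantity $\sum_{Q\in\mathcal F_w}(2\operatorname{rk}Q-1)$ drops whenever $\mathcal F_{w+1}\ne\mathcal F_w$. Hence $\mathcal F_w$ equals a fixed system $\mathcal F$ for large $w$.

Suppose that $\mathcal F$ is non-empty, and let $Q$ be a member of maximal rank. Then $Q$ lies in an $N$-conjugate of $tQ't^{-1}$ for some member $Q'$. It is a free factor of that conjugate, and so equals it. Thus $t$ permutes the finitely many classes of maximal rank, and an element of $H\setminus N$ normalises $Q$. This contradicts Lemma 2.1, so $\mathcal F$ is empty.

**(b)** Let $\mathcal K=k((N))$, and consider the $m$-dimensional subspaces
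$$V_j=\mathcal K\otimes_{kA_j}I_{A_j}\subseteq\mathcal K\otimes_{kN}I_N .$$
We must show that $V_0\cap V_w=0$ for large $w$.

Cutting the line at $A_j$ gives $N=N'*A_j*N''$, where $N'*A_j$ contains the $A_i$ with $i\le j$, and $A_j*N''$ contains the $A_l$ with $l\ge j$. Hence
$$V_i\cap V_l\subseteq V_j\qquad(i\le j\le l).$$
So the spaces $V_0\cap V_w$ decrease, and their dimension is constant for $w\ge w_0$. Conjugation by $t$ preserves the order on $N$, and carries $V_j$ semilinearly onto $V_{j+1}$. Therefore, for $w\ge w_0$, the three spaces
$$V_{-w}\cap V_0,\qquad V_{-w}\cap V_w,\qquad V_0\cap V_w$$
have the same dimension. The middle one lies in the other two, so all three are the same space $V$. Fix such a $w$ for which (a) also holds.

Identify $V_0$ with $\mathcal K^m$ by means of a basis of $A_0$. Put $F'=F_{0,w}$ and $Z=I_{F'}/I_{A_w}^{F'}$, a free $kF'$-module. Then $V=V_0\cap V_w$ is the left kernel of the matrix over $kF'$ that describes the natural map $I_{A_0}\to Z$. So the reduced row echelon basis of $V$ has entries in $k((F_{0,w}))$.

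In the same way, since $V=V_{-w}\cap V_0$, this basis has entries in $k((F_{-w,0}))$. As $F_{-w,0}\cap F_{0,w}=A_0$, its entries lie in $k((A_0))$.

Suppose that $V\ne0$. Then some non-zero $v\in k((A_0))\otimes_{kA_0}I_{A_0}$ has zero image in $k((F'))\otimes_{kF'}Z$. Since $Z$ is free and (2.1) is injective, $v$ already has zero image in $k((A_0))\otimes_{kA_0}Z$.

Now $Z$ is the kernel of the augmentation $k[F'/A_w]\to k$. By (a), $A_0$ acts freely on $F'/A_w$. So there is an $A_0$-equivariant map $F'/A_w\to A_0$ sending the trivial coset to $1$. It induces a $kA_0$-linear left inverse of $I_{A_0}\to Z$. Hence $v=0$, a contradiction. ∎

## 6. Finite quotients of modules

### 6.1 Modules over free groups

The first lemma is a known linear form of Marshall Hall's theorem; compare [RR]. The second is a linear analogue of the combination theorem of Gitik [Git].

**Lemma 6.1.** *Let $F$ be a free group of finite rank and let $U$ be a finitely presented $kF$-module. Every finite-dimensional subspace of $U$ injects into a finite quotient module.*

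*Proof.* Let $u_1,\dots,u_n$ generate $U$, and let $D$ be the span of the $gu_i$ with $|g|\le r$. Take $r$ so large that $D$ contains the given subspace and the defining relations involve only elements $g$ with $|g|\le r$.

For each basis element $x$ of $F$, extend the isomorphism $x\colon D\cap x^{-1}D\to xD\cap D$ to a linear automorphism of $D$. This defines a new action of $F$ on $D$. By induction on $|g|\le r$, the new action sends $u_i$ to $gu_i$. So the relations of $U$ hold in $D$, and we obtain a homomorphism $U\to D$ that is the identity on $D$. ∎

A pair $C_1,C_2\le F$ is **malnormal** if $C_i\cap gC_jg^{-1}\ne1$ implies that $i=j$ and $g\in C_i$.

**Lemma 6.2.** *Let $F$ be free of finite rank, and let $C_1,C_2$ be a malnormal pair of finitely generated subgroups. Let $U$ be a finitely presented $kF$-module, and let $X_i\subseteq U$ be finitely generated $kC_i$-submodules.*

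*Then there is a finite-dimensional subspace $D\subseteq U$ with the following property. If $K_i\le X_i$ are $kC_i$-submodules with $K_i\cap D=0$, then*
$$X_i\cap(kF\cdot K_1+kF\cdot K_2)=K_i\qquad(i=1,2).$$

*Proof.* Let $T$ be the Cayley tree of $F$, and write $\mathsf B(x,r)$ for its balls. Choose a finite-dimensional subspace $S$ that generates $U$ and contains generating sets of $X_1$ and $X_2$.

A linear functional $u\in U^*$ is recorded by the function $F\to S^*$, $h\mapsto u_h$, where $u_h(s)=u(hs)$. Since $U$ is finitely presented, there is $\rho$ with the following property: a function $F\to S^*$ comes from a functional provided that, on each ball of radius $\rho$, it agrees with one that does.

A **wall** is a coset $Y=gC_i$, labelled by the index $i$. Put $X_Y=gX_i$ and $K_Y=gK_i$, and note that $X_Y\subseteq\sum_{h\in Y}hS$. Let $T_Y$ be the convex hull of $Y$, and let $o(Y)$ be its vertex nearest to $1$.

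Each $C_i$ acts cocompactly on its convex hull. So each vertex lies in finitely many $T_Y$, and there is $c$ such that every $T_Y$ lies within distance $c$ of $Y$. There is also $\ell$ such that $\operatorname{diam}(T_Y\cap T_{Y'})\le\ell$ for distinct walls. Indeed, by the pigeonhole principle a long common path yields a non-trivial element stabilising both walls, which malnormality forbids. Set
$$D=\sum_{|g|\le\ell+2\rho+c}gS,$$
and let $K_1,K_2$ be as in the statement.

*Claim.* For every wall $Y$ and every $u\in U^*$, there is $v\in U^*$ such that:

- $u+v$ vanishes on $K_Y$;
- $v_h=0$ whenever $|h|\le|o(Y)|$;
- $v$ vanishes on $X_{Y'}$ for every wall $Y'\ne Y$ with $|o(Y')|\le|o(Y)|$.

Write $o=o(Y)$, and choose $g\in Y$ within distance $c$ of $o$. Since $K_Y\cap gD=0$, there is $v'\in U^*$ that equals $-u$ on $K_Y$ and vanishes on $gD$. In particular, $v'_h=0$ for $h\in\mathsf B(o,\ell+2\rho)$.

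Let $\Delta$ be the union of the components of $T\setminus\mathsf B(o,\ell)$ that meet $T_Y$. Put $v_h=v'_h$ for $h\in\Delta$, and $v_h=0$ otherwise. A ball of radius $\rho$ lies either in one component or in $\mathsf B(o,\ell+2\rho)$. On it, $v$ therefore agrees with $v'$ or with $0$. So $v$ is a functional. As $Y\subseteq\Delta\cup\mathsf B(o,\ell)$, we have $v=v'$ on $X_Y$. This gives the first property.

For $h\in\Delta$, the geodesic from $1$ to $h$ passes through $o$ and then follows $T_Y$ for at least $\ell+1$ edges. This gives the second property. If $h$ also lay in $T_{Y'}$ with $|o(Y')|\le|o|$, these edges would lie in $T_{Y'}$, forcing $Y'=Y$. This gives the third property and proves the claim.

Now let $x\in X_i\setminus K_i$, and choose $u\in U^*$ with $u(K_i)=0$ and $u(x)\ne0$. List the walls in order of non-decreasing $|o(Y)|$, beginning with $C_i$. Correct $u$ by the claim at each later wall in turn.

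Each $u_h$ changes only finitely often, so the process converges to a functional. No correction alters the values on $X_{Y'}$ for an earlier wall $Y'$. The limit therefore vanishes on every $K_Y$, but not on $x$. Hence $x\notin kF\cdot K_1+kF\cdot K_2$. ∎

### 6.2 Modules over parafree groups

**Theorem 6.3 (Residual finiteness of modules).** *Let $G$ be parafree, let $E$ be a finitely presented $kG$-module, and let $0\ne e\in E$. Then $e$ survives in some finite quotient module of $E$.*

*Proof.* Assume that $G\ne1$. Take $H$ as in Proposition 5.1 and put $R=kH$. The module $E$ is finitely presented over $R$. An $R$-map from $E$ to a finite module $V$ factors through a $kG$-map to the finite module $\operatorname{Hom}_R(kG,V)$. So it suffices to work over $R$.

**Step 1: splitting the module.** Take a finite presentation of $E$ with generators $e=e_1,\dots,e_n$. Write the group elements occurring in its relations as words in $t$ and a basis of $F$. Let $S$ be the span of the $ge_i$, where $g$ runs over the terminal segments of these words, including the empty word. Put
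$$X=kA\cdot S,\qquad U=kF\cdot(S+tS).$$
Then $X\subseteq U$ is a $kA$-submodule and $tX\subseteq U$ is a $kB$-submodule. Define
$$\iota,\kappa\colon R\otimes_{kA}X\to R\otimes_{kF}U,\qquad \iota(r\otimes x)=r\otimes x,\quad \kappa(r\otimes x)=rt^{-1}\otimes tx.$$
We claim that the following sequence is exact:

$$0\longrightarrow R\otimes_{kA}X\xrightarrow{\ \iota-\kappa\ }R\otimes_{kF}U\longrightarrow E\longrightarrow0.\tag{6.1}$$

The first two modules are direct sums indexed by the edges and by the vertices of the Bass–Serre tree of $H$. Each edge summand maps injectively to the summands at its two ends. Looking at a leaf of the support of an element shows that $\iota-\kappa$ is injective.

Write $[u]$ for the class of $1\otimes u$ in the cokernel. Then $g[u]=[gu]$ for $g\in F$, and $t[x]=[tx]$ for $x\in X$. By induction, $g[e_i]=[ge_i]$ for all the terminal segments $g$. So the $[e_i]$ generate the cokernel and satisfy the relations of $E$. This proves the claim.

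**Step 2: $X$ and $U$ are finitely presented.** Put $\mathcal K=k((H))$ and
$$\mathcal T_X=\operatorname{Tor}_1^{kA}(\mathcal K,X),\qquad \mathcal T_U=\operatorname{Tor}_1^{kF}(\mathcal K,U).$$
From (6.1) we obtain an exact sequence
$$\mathcal T_X\xrightarrow{\ \iota-\kappa\ }\mathcal T_U\longrightarrow\operatorname{Tor}_1^R(\mathcal K,E).$$
The last term is finite-dimensional over $\mathcal K$, because $E$ is finitely presented.

We show that $(\iota,\kappa)\colon\mathcal T_X\oplus\mathcal T_X\to\mathcal T_U$ is injective, by a twisting argument in the spirit of [KS]. Let $\Omega=\mathcal K\otimes_kU$, with the right $F$-action $(d\otimes u)g=dg\otimes g^{-1}u$. Then
$$\mathcal T_U=H_1(F;\Omega)\subseteq\Omega\otimes_{kF}I_F=\Omega^f.$$
In the same way, the two copies
$$\mathcal T_X=H_1(A;\mathcal K\otimes_kX)\qquad\text{and}\qquad\mathcal T_X\cong H_1(B;\mathcal K\otimes_ktX)$$
embed in $\Omega\otimes_{kA}I_A=\Omega^m$ and in $\Omega\otimes_{kB}I_B=\Omega^m$. Under these embeddings, $(\iota,\kappa)$ is a restriction of $\Lambda\colon\Omega^{2m}\to\Omega^f$.

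The module $\Omega$ embeds in the space of series $\sum_{g\in H}g\otimes u_g$ with well-ordered support. This space is a right $k((F))$-module under
$$\Bigl(\sum_g g\otimes u_g\Bigr)\Bigl(\sum_h c_hh\Bigr)=\sum_{g,h}c_h\,gh\otimes h^{-1}u_g.$$
By Proposition 5.1(b), $\Lambda$ has a right inverse over $k((F))$. So $\Lambda$ is injective on $\Omega^{2m}$, as required.

It follows that $\iota$ is injective and that $\iota(\mathcal T_X)\cap(\iota-\kappa)(\mathcal T_X)=0$. Hence $\mathcal T_X$ embeds in $\operatorname{Tor}_1^R(\mathcal K,E)$. So $\mathcal T_X$ is finite-dimensional, and then so is $\mathcal T_U$.

Submodules of free $kF$-modules are free [Coh]. The module of relations among $n'$ generators of $U$ is therefore free, of rank at most $n'+\dim\mathcal T_U$. Thus $U$ is finitely presented over $kF$. The same argument applies to $X$ over $kA$.

**Step 3: constructing the finite module.** Free factors are malnormal, so Proposition 5.1(a) shows that $A,B$ is a malnormal pair. Let $D$ be given by Lemma 6.2 for the submodules $X,tX\subseteq U$.

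By Lemma 6.1, there is a $kA$-submodule $K\le X$ of finite codimension with
$$K\cap(D+t^{-1}D+ke)=0.$$
It is finitely generated, since it has finite codimension in a finitely generated module over a finitely generated algebra. So $U/(kF\cdot K+kF\cdot tK)$ is finitely presented. By Lemma 6.2, it contains $X/K$ and $tX/tK$. By Lemma 6.1, it has a finite quotient $\bar U$ into which both of these inject.

Choose a characteristic finite-index subgroup of $F$ that acts trivially on $\bar U$, and let $\bar F$ be the quotient. Since $A$ and $B$ are free factors, $\theta$ extends to an automorphism of $F$. It therefore induces an isomorphism $\bar A\to\bar B$ between the images of $A$ and $B$ in $\bar F$.

Embed $\bar U$ in a finitely generated free $k\bar F$-module $V$. Then $V$ is a $k\bar A$-module in two ways, by inclusion and through $\theta$. Both are free of the same rank, so they are injective and isomorphic.

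Multiplication by $t$ gives an isomorphism $X/K\to tX/tK$ between submodules of these two modules. It extends to their injective hulls, whose complements are isomorphic by the Krull–Schmidt theorem. Hence it extends to a linear automorphism $\tau$ of $V$ such that $\tau(av)=\theta(a)\tau(v)$ for all $a\in A$.

Letting $t$ act as $\tau$ makes $V$ a finite $R$-module. By (6.1), the map $U\to V$ extends to an $R$-map $E\to V$. It does not kill $e$, because $e\in X\setminus K$. ∎

**Corollary 6.4.** *Finitely generated subgroups of parafree groups are closed in the profinite topology.*

*Proof.* Let $S\le G$ be finitely generated and let $g\notin S$. The module $k[G/S]=kG/I_S^G$ is finitely presented, so $gS-S$ survives in a finite quotient. The stabiliser of the image of the coset $S$ has finite index, contains $S$ and omits $g$. ∎

### 6.3 Remeslennikov's question

**Corollary 6.5.** *A parafree group $G$ that is not free has a finite-index subgroup $G_1$ with $H^2(G_1;k)\ne0$.*

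*Proof.* By Theorem C, $G$ is of type FP and $\operatorname{cd}G\le2$. So $E=H^2(G;kG)$ is a finitely presented right $kG$-module, and $H^2(G;V)=E\otimes_{kG}V$ for every $kG$-module $V$.

A torsion-free group of cohomological dimension at most one over $k$ is free [DD, §IV.3]. Hence $E\ne0$. By Theorem 6.3, with sides exchanged, $E$ has a non-zero finite quotient. Let $G_1$ be a finite-index normal subgroup that acts trivially on it. Then
$$H^2(G_1;k)=H^2(G;k[G/G_1])=E\otimes_{kG}k[G/G_1]\ne0.\qquad∎$$

*Proof of Theorem D.* Jaikin-Zapirain [Jai1] proved that a finitely generated residually finite group with the profinite completion of a free group is parafree. This applies to the given group $G$. It also applies to each finite-index subgroup $G_1$, because $\widehat{G_1}$ is an open subgroup of $\widehat{F_n}$.

Thus $H_1(G_1;\mathbb Z)$ is torsion-free, and $H_2(G_1;\mathbb Z)=0$ by Theorem C. So $H^2(G_1;k)=0$ for every such $G_1$. By Corollary 6.5, $G$ is free. Its abelianisation shows that it has rank $n$. ∎

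## 7. Recognising parafree groups

### 7.1 A criterion for embedding into a free pro-$p$ group

Every invisible set lies in $\gamma_\omega W$. Theorem C provides a converse.

**Lemma 7.1.** *If $W$ has free nilpotent genus, then $\gamma_\omega W$ is the normal closure of an invisible finite set.*

*Proof.* Put $K=\gamma_\omega W$. The group $G=W/K$ is parafree, and hence finitely presented. So $K$ is the normal closure of a finite set. In the exact sequence
$$H_2(G;\mathbb Z)\to K/[K,W]\to W_{\rm ab}\to G_{\rm ab},$$
the first term vanishes and the last map is an isomorphism. Hence $K=[K,W]$. ∎

**Theorem 7.2 (Characterisation of parafree groups).** *For a finitely generated group $W\neq1$, the following are equivalent.*

- *(i) $W$ is parafree.*
- *(ii) $H_1(W;\mathbb Z)$ is torsion-free, $H_2(W;\mathbb Z)=0$, and no invisible finite set contains a non-trivial element.*
- *(iii) $H_1(W;\mathbb Z)$ is torsion-free, $H_2(W;\mathbb Z)=0$, and some $p$-open subgroup has a $p$-independent factor splitting.*

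*Proof.* We begin with necessity. Let $W$ be parafree. Theorem C gives the homological conditions, and (ii) follows since $\gamma_\omega W=1$.

Take $H$ from Proposition 5.1. The cokernel of $\Lambda$ over $k((H))$ has dimension $f-2m$. By Proposition 2.2, its cokernel over some $kP$ has dimension less than $(f-2m+1)|P|$. Equivalently, its kernel over $kP$ has dimension less than $|P|$. This proves (iii).

We turn to sufficiency. Under either (ii) or (iii), Stallings' theorem shows that $W$ has free nilpotent genus. It remains to show that $K=\gamma_\omega W$ is trivial. Under (ii), this is Lemma 7.1.

Assume (iii), with $p$-open subgroup $H$, and define $\phi$ and $N$ as in Section 5. The group $K$ lies in every $p$-open subgroup of $W$. So it lies in $H$ and dies in every finite $p$-quotient of $H$. In particular $K\le N$, and so $K$ is free. It suffices to prove that $H_1(K;k)=0$.

The group $\bar H=H/K$ is $p$-open in the parafree group $W/K$, so Proposition 2.2 applies to it. Choose a bi-order on $\bar H$ in which $\phi(g)>0$ implies $g>1$. Put
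$$R=k\bar H,\qquad\mathcal K=k((\bar H)),\qquad M=R\otimes_{kH}I_H.$$
By $p$-independence and Proposition 2.2, the rows of $\Lambda$ are independent over $\mathcal K$. By Shapiro's lemma, the kernel of the surjection $M\to I_{\bar H}$ is $H_1(K;k)$.

Let $P=H/H'$ be a finite $p$-quotient. The modules $kP\otimes_RM$ and $kP\otimes_RI_{\bar H}$ are extensions of $I_P$ by $H_1(H';k)$ and $H_1(H'/K;k)$ respectively. These two groups agree, because $K$ lies in the $p$-open subgroup $H'^p[H',H']$. By Proposition 2.2, the surjection
$$\mathcal K\otimes_RM\to\mathcal K\otimes_RI_{\bar H}$$
is therefore an isomorphism. So it is enough to show that $M\to\mathcal K\otimes_RM$ is injective.

Fox calculus presents $M$ as $R^{f+1}$ modulo the rows of the matrix $(t\alpha-\beta\mid\eta)$, where $\eta$ is the column with entries $1-\theta(x_i)$. Suppose that $y\in R^{f+1}$ has zero image in $\mathcal K\otimes_RM$. Then
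$$y=\lambda\,(t\alpha-\beta\mid\eta)\qquad\text{for some }\lambda\in\mathcal K^m.$$
Let $\lambda_j$ be the part of $\lambda$ supported on $\phi^{-1}(j)$. By the choice of order, $\lambda_j=0$ for $j\ll0$. Let $y_j$ be the corresponding part of the first $f$ coordinates of $y$. Then
$$y_j=\lambda_{j-1}t\alpha-\lambda_j\beta.$$
Since $\beta$ has a right inverse over $kF$, induction on $j$ gives $\lambda_j\in R^m$ for every $j$. For $j\gg0$ we have $y_j=0$, that is, $(\lambda_{j-1}t,-\lambda_j)\Lambda=0$. This forces $\lambda_j=0$.

Thus $\lambda\in R^m$, and $y$ is zero in $M$. Hence $H_1(K;k)=0$ and $K=1$. ∎

### 7.2 General fundamental groups

*Proof of Theorem A.* The Mayer–Vietoris sequence gives short exact sequences
$$0\to\operatorname{coker}\partial_2\to H_2(W;\mathbb Z)\to\ker\partial_1\to0,$$
$$0\to\operatorname{coker}\partial_1\to H_1(W;\mathbb Z)\to H_1(\Gamma;\mathbb Z)\to0.$$
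As $H_1(\Gamma;\mathbb Z)$ is free abelian, conditions (1) and (2) together say exactly that $H_2(W;\mathbb Z)=0$ and $H_1(W;\mathbb Z)$ is torsion-free. The result now follows from Theorem 7.2. ∎

### 7.3 Algorithms

**Lemma 7.3.** *The finite presentations of parafree groups form a recursively enumerable set.*

*Proof.* Presentations of the trivial group can be enumerated. For a non-trivial group $W=\Phi/\mathcal R$, with $\Phi$ free, we search for a verification of Theorem 7.2(iii). The group $H_1(W;\mathbb Z)$ is computable.

By Hopf's formula, $H_2(W;\mathbb Z)$ is the kernel of $\mathcal R/[\Phi,\mathcal R]\to\Phi_{\rm ab}$. The source is an abelian group generated by the relators, so linear algebra yields finitely many words that generate this kernel. If they all lie in $[\Phi,\mathcal R]$, an enumeration of that subgroup will confirm it.

Finally, enumerate the $p$-open subgroups $H$, their Reidemeister–Schreier presentations, and all Tietze transforms of these. Enumerate also the factor splittings, each given by two bases of a free group, and the finite $p$-quotients of $H$. The condition on $\Lambda$ is a finite computation. So a $p$-independent factor splitting will be found if one exists. ∎

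*Proof of Theorem B.* Note first that the invisible finite subsets of a finitely presented group can be enumerated.

**(1)** Run three searches in parallel.

- Try to verify that $W$ is parafree, using Lemma 7.3.
- Look for $i$ such that $W/\gamma_iW\not\cong F_n/\gamma_iF_n$, where $n$ is the minimal number of generators of $W_{\rm ab}$. The first group is a quotient of the second, which is torsion-free. So this amounts to comparing two computable Hirsch lengths.
- Look for an invisible finite set that contains a non-trivial element, using the solution to the word problem.

The first search halts exactly when $W$ is parafree. The other two can halt only when it is not, and in that case one of them does, by Lemma 7.1.

**(2)** The input consists of finite presentations of the vertex groups and the images of finite generating sets of the edge groups. By Corollary 6.4, membership in finitely generated subgroups of the vertex groups is uniformly decidable. The normal form theorem for graphs of groups then solves the word problem in the fundamental group, and (1) applies.

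**(3)** Search for an invisible finite set $S$ such that $W/\langle\langle S\rangle\rangle$ is parafree. By Lemmas 7.1 and 7.3, one will be found. For any such $S$ we have $\langle\langle S\rangle\rangle=\gamma_\omega W$. The quotient is finitely presented and residually finite, so its word problem is uniformly solvable.

Finally, let $W=\langle U,t\mid tut^{-1}=v\rangle$, where $U$ is parafree and $uv^{-1}$ is not a proper power in $U_{\rm ab}$. By Theorem C and the Mayer–Vietoris sequence, $H_2(W;\mathbb Z)=0$ and $H_1(W;\mathbb Z)$ is torsion-free. So $W$ has free nilpotent genus. Condition $(*)$ says precisely that $u\ne1$ in $W/\gamma_\omega W$, and we have just shown that this is decidable. ∎

## References

- [Bau67] G. Baumslag, *Groups with the same lower central sequence as a relatively free group. I*, Trans. Amer. Math. Soc. 129 (1967), 308–321.
- [Bau69] G. Baumslag, *Groups with the same lower central sequence as a relatively free group. II*, Trans. Amer. Math. Soc. 142 (1969), 507–538.
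- [Bou] A. K. Bousfield, *Homological localization towers for groups and Π-modules*, Mem. Amer. Math. Soc. 186 (1977).
- [BR] M. R. Bridson and A. W. Reid, *Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag*, Int. Math. Res. Not. (2015).
- [Bro] K. S. Brown, *Cohomology of Groups*, Springer, 1982.
- [Coh] P. M. Cohn, *Free ideal rings*, J. Algebra 1 (1964).
- [DD] W. Dicks and M. J. Dunwoody, *Groups Acting on Graphs*, Cambridge University Press, 1989.
- [FH] M. Feighn and M. Handel, *Mapping tori of free group automorphisms are coherent*, Ann. of Math. 149 (1999).
- [Fis] S. P. Fisher, *On the cohomological dimension of kernels of maps to $\mathbb Z$*.
- [FK] S. P. Fisher and K. Klinge, *Dimension drop in residual chains*.
- [FLS] S. P. Fisher, M. Linton and P. Sánchez-Peralta, *Coherent RFRS groups*, arXiv:2603.16763.
- [Gab] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002), 93–150.
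- [Git] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).
- [IM] V. Ionin and R. Mikhailov, *The Parafree Conjecture for Lie rings and associative algebras*, arXiv:2608.20570.
- [Jai1] A. Jaikin-Zapirain, *The finite and soluble genus of finitely generated free groups*.
- [Jai2] A. Jaikin-Zapirain, *Free $\mathbb Q$-groups are residually torsion-free nilpotent*, arXiv:2212.00402.
- [JM] A. Jaikin-Zapirain and I. Morales, *Parafree graphs of groups with cyclic edge groups*, arXiv:2110.11655.
- [Kie] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).
- [KL] D. Kielak and M. Linton, *Virtually free-by-cyclic groups*, Geom. Funct. Anal. 34 (2024).
- [KS] D. Kielak and B. Sun, *Agrarian and $\ell^2$-Betti numbers of locally indicable groups, with a twist*, Math. Ann. (2024).
- [Koc] D. H. Kochloukova, *The free multiplicative Lie algebra $L(P)$ for a finitely generated parafree group $P$*, arXiv:2609.19595.
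- [Lev] J. P. Levine, *Link concordance and algebraic closure, II*, Invent. Math. 96 (1989).
- [Lin] M. Linton, *Embedding finitely generated free-by-cyclic groups in {finitely generated free}-by-cyclic groups*, arXiv:2510.10178.
- [Mor] I. Morales, *Embeddings into pro-$p$ groups and the construction of parafree groups*, arXiv:2109.12341.
- [OS] B. Okun and K. Schreve, *Orders and fibering*, arXiv:2403.16102.
- [RR] A. Rosenmann and S. Rosset, *Ideals of finite codimension in free algebras and the FC-localization*, Pacific J. Math. 162 (1994).
- [Sta] J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965), 170–181.
- [Wil] H. Wilton, *Essential surfaces in graph pairs*, J. Amer. Math. Soc. 31 (2018).
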